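# Power-law fluctuations of first-passage times in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the passage time $T(0,x)$ of first-passage percolation on $\mathbb Z^d$ fluctuates by at least $|x|^{1/(4000d)}$, for every $d\ge2$ and in every direction. We assume only the standard bound on the atom at the bottom of the weight distribution. For $d\geq3$ it was open whether the fluctuations diverge at all. The proof separates the geodesic into conditionally independent pieces, at every scale.

## 1. Introduction

Give the edges of $\mathbb Z^d$ independent weights $\omega_e$ with law $\mu$ on $[0,\infty)$. Let $T(0,x)$ be the infimum of the weights of paths from $0$ to $x$. Paths are self-avoiding, and $|x|$ is the $\ell^1$ norm. Put $r=\min\operatorname{supp}\mu$. As usual, $\mu$ is called *useful* if

$$\mu(\{r\})<p_c\ \text{ when } r=0,\qquad \mu(\{r\})<\vec p_c\ \text{ when } r>0,$$

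where $p_c$ and $\vec p_c$ are the thresholds for bond and oriented bond percolation. Every atomless law is useful. Without this condition the fluctuations can be bounded [DHHX, Remark 1].

### Previous results

For $d\ge3$, the best lower bound on $\operatorname{Var}T(0,x)$ was a constant, due to Kesten [K2]; see [ADH, DHHX]. It was not known whether $T(0,x)$ could be tight about its median. Nor was it known whether there is an upper critical dimension above which the fluctuation exponent $\chi$ vanishes. Alexander [Al] studies the consequences of that possibility. Zhang [Z] and Nakajima [N] proved divergence for different quantities, the shape fluctuations and the non-random fluctuations.

For $d=2$, the best bound valid in all directions was of order $\sqrt{\log|x|}$. It is due to Pemantle and Peres [PP] and Newman and Piza [NP], and was strengthened in [C, BC2, DHHX]. Elboim [E] proved the corresponding small-ball bound for absolutely continuous weights. The bound $\chi\ge1/8$ of [NP] is planar and requires a direction in which the limit shape is curved. The recent power-law estimate [AB] in all dimensions is an upper bound, for rotationally invariant models.

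### New results

**Theorem 1.** *Let $d\ge2$ and let $\mu$ be useful. Then*
$$\lim_{|x|\to\infty}\ \sup_{a\in\mathbb R}\ \mathbb P\big(a\le T(0,x)\le a+|x|^{1/(4000d)}\big)=0 .$$
*In particular, $\operatorname{Var}T(0,x)\ge\frac15|x|^{1/(2000d)}$ for all large $|x|$.*

There is no moment or curvature assumption. Thus $\chi$ does not vanish in any finite dimension. The constant $4000$ is not optimized.

For $x\in\mathbb Z_+^d$, the *last-passage time* is the largest sum of i.i.d. real vertex weights along a coordinatewise nondecreasing lattice path from $0$ to $x$.

**Theorem 2.** *Let $d\ge2$ and let the weight law be absolutely continuous. Let $X_x$ be the last-passage time to $x$, or let $X_x=T(0,x)$ with weights of finite variance. Then, for $x\neq0$,*
$$\sup_a\mathbb P(a\le X_x\le a+1)\le C|x|^{-1/(1000d)}.$$

Both theorems follow from a statement about finite graphs. Let $G$ be either a finite undirected graph with numbers $\alpha_e\ge0$ on its edges, or a finite directed acyclic graph with $\alpha_e\in\mathbb R$. Fix a set $\mathcal S$ of edges. Let $(t_e)_{e\in\mathcal S}$ be independent and uniform on $\{0,1\}$, let $t_e=0$ off $\mathcal S$, and put $\omega_e=\alpha_e+t_e$.

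Number the edges $e_1,e_2,\dots$ and set $\zeta(e_i)=2^{-i}$. *The geodesic* between two vertices is the path of least weight, with ties broken by least total $\zeta$. Fix vertices $o,o'$ joined by a path, and let $T$ be the weight of the geodesic from $o$ to $o'$.

**Theorem 3.** *Let $D\ge1$ and $0<\delta<1$, and suppose $G$ has at most $n^D$ vertices. Let $\mathcal G$ be the event that the geodesic from $o$ to $o'$ has at most $n$ edges in $\mathcal S$ and at least $\delta n$ edges with $t_e=1$. Then for all $a\in\mathbb R$ and $w\ge0$,*
$$\mathbb P(\mathcal G,\ a\le T\le a+w)\le C(D,\delta)\,(w+1)\,n^{-1/(900D)}.$$

### The idea

One motivation is the treatment of directed polymers by Bakhtin and Seo [BS], which builds on Mukherjee and Varadhan [MV] and Bates and Chatterjee [BC1]. There, well-separated pieces of a measure are placed on separate layers with independent environments [BS, §3.3]. A strict convexity inequality then limits how well independent layers can stay in balance [BS, Lemma 7.2].

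Our proof, a finite induction along the geodesic, has a loosely similar step. A path is the geodesic exactly when each of its subpaths beats every detour. Split a stretch of the path into thirds. The two outer thirds interact only through detours that jump over the middle third. Without those constraints they are conditionally independent layers, and this yields a strict gain (Lemma 7). We iterate through all scales. Relaxing the constraints costs only a polynomial factor in total, because the relaxed path is still a concatenation of two geodesics (Lemma 6).

No theorem from those three papers is needed. The only outside ingredient in Theorem 3 is the four functions theorem.

## 2. Log-concave sequences

Call $p:\mathbb Z\to[0,\infty)$ *log-concave* if $p(a)p(b)\le p(a+j)p(b-j)$ whenever $0\le j\le b-a$. Its support is then an interval, on which $p(s-j)/p(s)$ is nondecreasing in $s$ for each $j\ge0$.

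For finitely supported $p$, an integer $u\ge1$ and $L>0$, put $\|p\|=\sum_sp(s)$ and
$$\theta(p;u,L)=\sum_s\big(p(s)-e^Lp(s-u)\big)_+ .$$
This measures the mass that cannot be moved down by $u$ at a multiplicative cost $e^L$.

**Lemma 4.** *Let $p$ be finitely supported and log-concave. Then:*

(a) $\theta(p;2u,2L)\le(1+e^L)\,\theta(p;u,L)$;

(b) $\theta(p;u,L)\le\theta(p;2u,2L)$;

(c) $\max p\le4\theta(p;u,L)+2(L+1)\|p\|/u$.

*Proof.* (a) Take positive parts in
$$p(s)-e^{2L}p(s-2u)=[p(s)-e^Lp(s-u)]+e^L[p(s-u)-e^Lp(s-2u)].$$

(b) If $p(s)>e^Lp(s-u)$, then $p(s-2u)p(s)\le p(s-u)^2$ gives $e^{2L}p(s-2u)\le e^Lp(s-u)$. Compare the two sums term by term.

(c) Assume $\|p\|=1$. Put $M=\max p$, $F(s)=\sum_{j\le s}p(j)$ and $\bar F(s)=\sum_{j\ge s}p(j)$. On the support, $p/F$ is nonincreasing and $p/\bar F$ is nondecreasing.

Let $s_1$ be the least integer with $F(s_1)\ge\frac12$. For $s\ge s_1$ in the support, $p(s)\le p(s)/F(s)\le2p(s_1)$. Using $\bar F$ gives the same bound for $s\le s_1$. So $p(s_1)\ge M/2$, and hence $F(s-1)\le(1-M/2)F(s)$ for all $s\le s_1$. Therefore
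$$\theta(p;u,L)\ge F(s_1)-e^LF(s_1-u)\ge F(s_1)\big(1-e^{L-Mu/2}\big).$$
If $M>2(L+1)/u$, the right side is at least $\frac14\ge M/4$. ∎

An *interval weight* on $\{0,1\}^m$ is a finite product $g(t)$ of factors $\varphi(t_{i+1}+\dots+t_j)$, each with its own log-concave $\varphi$ and indices $0\le i\le j\le m$. Put $X_i=t_1+\dots+t_i$, and let $q(x)$ be the total $g$-mass of $\{X_m=x\}$. When $q(x)>0$, let $\nu_x$ be the law of $X=(X_0,\dots,X_m)$ under $g$, conditioned on $X_m=x$.

The next lemma is a standard property of height functions with convex interactions; compare [S].

**Lemma 5.** *The sequence $q$ is log-concave. If $u\ge0$, $q(x)q(x+u)>0$, and $\Psi:\mathbb Z^{m+1}\to[0,\infty)$ is nonincreasing in each coordinate, then*
$$\nu_x[\Psi(X+u\mathbf 1)]\le\nu_{x+u}[\Psi(X)]\le\nu_x[\Psi(X)].$$

*Proof.* The four functions theorem [AD] applies to nonnegative, finitely supported functions on $\mathbb Z^{m+1}$. It says that if $f_1(X)f_2(X')\le f_3(X\vee X')f_4(X\wedge X')$ for all $X,X'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

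Regard $g$ as a function of $X\in\mathbb Z^{m+1}$, with $X_0$ free, by including the factors $1\{X_i-X_{i-1}\in\{0,1\}\}$. Every factor is a log-concave function of a difference $X_j-X_i$. The values of this difference at $X\vee X'$ and $X\wedge X'$ lie between its values at $X$ and $X'$, and have the same sum. So the functions $g_{a,b}=g\,1\{X_0=a,X_m=b\}$ satisfy
$$g_{a,b}(X)\,g_{a',b'}(X')\le g_{a\vee a',\,b\vee b'}(X\vee X')\;g_{a\wedge a',\,b\wedge b'}(X\wedge X').\tag{1}$$

The mass of $g_{a,b}$ is $q(b-a)$. The boundary values $(0,b)$ and $(j,a+j)$ therefore give $q(b)q(a)\le q(b-j)q(a+j)$ for $0\le j\le b-a$.

Now let $a\le a'$ and $b\le b'$. Multiply the left side of (1) by $\Psi(X')$ and the right side by $\Psi(X\wedge X')$, which is at least as large. The four functions theorem shows that the normalized mean of $\Psi$ under $g_{a',b'}$ is at most that under $g_{a,b}$. Apply this to the boundary values $(0,x)\le(0,x+u)\le(u,x+u)$. ∎

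## 3. Proof of Theorem 3

Constants in this section depend only on $D$ and $\delta$, and we may assume $n$ is large.

Replace $\alpha$ by $\alpha+\varepsilon\zeta$ with $\varepsilon>0$ small. This leaves all geodesics unchanged and alters $T$ by at most $1$. So we may assume that, for every $t$, distinct paths with the same endpoints have distinct weights.

Put $N=\lceil\sqrt n\rceil$ and $s_0=\lfloor\delta N/8\rfloor$. Let $H$ be the largest integer with $2\cdot3^H\le s_0$, and let $U=2^H$. Since $H2^H\le3^H$,
$$2HU\le s_0,\qquad c\sqrt n\le3^H\le N.\tag{2}$$

### 3.1. Marked paths

Define a log-concave function by $\phi(s)=0$ for $s<s_0$ and $\phi(s)=\min(1,e^{s-2s_0})$ for $s\ge s_0$.

Let $\gamma$ be a path from $o$ to $o'$ with at most $n$ edges in $\mathcal S$. Divide those edges, in order along $\gamma$, into *blocks* of $N$ edges, the last possibly shorter. There are at most $N$ blocks. For a block $Q$ put $S_Q=\sum_{e\in Q}t_e$. Given $t$, select each block independently with probability $\phi(S_Q)$.

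A *marked path* $\Gamma$ is such a path $\gamma$ together with $3^H$ of its blocks, $Q_1,\dots,Q_{3^H}$, listed in order. Let $\rho_\Gamma(t)$ be the probability that these are the first $3^H$ selected blocks. Thus $\rho_\Gamma$ equals $\prod_i\phi(S_{Q_i})$ times a function of the variables outside the $Q_i$. For each $\gamma$,
$$\sum_{\Gamma\text{ marking }\gamma}\rho_\Gamma(t)\le1,\quad\text{with equality if }\sum_{e\in\gamma}t_e\ge\delta n.\tag{3}$$
For the equality, note that blocks with $S_Q<2s_0$ contribute at most $2s_0N\le\delta n/2$ to $\sum_{e\in\gamma}t_e$. So at least $\delta n/(2N)\ge3^H$ blocks are selected with probability one.

### 3.2. Windows and relaxed constraints

For a subpath $J$ of $\gamma$, write $\omega(J)$ for its weight. Let $\tau_J$ be the least weight of a path that joins the ends of $J$ and uses no edge of $\gamma$, with $\tau_J=\infty$ if there is none. It does not depend on the weights on $\gamma$. Cutting a competing path at its visits to $\gamma$ shows that
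$$\gamma\text{ is the geodesic}\iff\omega(J)\le\tau_J\text{ for every subpath }J.\tag{4}$$

A *window of height $h$* is a set $W=\{(i-1)3^h+1,\dots,i3^h\}\subseteq\{1,\dots,3^H\}$. The root $W^*$ has height $H$. A window of positive height has three children $W_1,W_2,W_3$, in order.

Given $\Gamma$, the *variables of $W$* are the $t_e$ with $e\in\bigcup_{i\in W}Q_i$, ordered along $\gamma$. Their sum is $S_W$. A subpath *covers* $W$ if it contains all these edges. Define allowances recursively by
$$r_{W^*}(J)=0,\qquad r_{W_i}(J)=r_W(J)+U\,1\{J\text{ covers }W_i\}.$$
Then $r_W(J)\le HU$, and $r_W(J)=0$ unless $J$ covers $W$. Put
$$f_{\Gamma,W}(t)=2^{-|\mathcal S|}\rho_\Gamma(t)\,1\{\omega(J)\le\tau_J+r_W(J)\text{ for all }J\}.$$

Fix an assignment $\eta$ of all variables other than those of $W$. Then $f_{\Gamma,W}$ is an interval weight in the variables of $W$. Let $p_{\Gamma,W,\eta}(s)$ be its mass on $\{S_W=s\}$, which is log-concave by Lemma 5. Define
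$$\Theta_W(u,L)=\sum_{\Gamma,\eta}\theta(p_{\Gamma,W,\eta};u,L).$$
By summation, Lemma 4(a) and (b) hold for $\Theta_W$.

### 3.3. The cost of relaxation

**Lemma 6.** (a) *For all $W,u,L$, we have $\Theta_W(u,L)\le n^D$.*

(b) *If $W$ has height $0$ and $L\ge L_1:=1+\log(16/\delta)$, then $\Theta_W(1,L)\le n^DNe^{-s_0}$.*

*Proof.* Suppose $f_{\Gamma,W}(t)>0$. Put $R=HU$ and take $i\in W$. Then $S_{Q_i}\ge s_0\ge2R$. So some vertex $z$ of $\gamma$ has, on each side, at least $R$ edges of $Q_i$ with $t_e=1$. We claim that the parts of $\gamma$ before and after $z$ are both geodesics.

In the directed acyclic case, a competitor to either part meets $\gamma$ only within that part. No subpath of that part covers $W$, so its constraints have zero allowance. The claim follows as in (4).

In the undirected case, let $\ell(v)$ be the weight of $\gamma$ from $o$ to its vertex $v$. Put $I=[\ell(z),\ell(z)+R]$, and let $\Phi(v)$ be the Lebesgue measure of $[0,\ell(v)]\setminus I$.

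- If $J$ covers $W$, then $\Phi$ increases along $J$ by $\omega(J)-R\le\tau_J$.
- Otherwise, $\Phi$ increases along $J$ by at most $\omega(J)\le\tau_J$.
- Across an edge $e$ of $\gamma$, it changes by at most $\omega_e$.

Cut any path from $o$ to $z$ at its visits to $\gamma$. These bounds show that its weight is at least $\Phi(z)-\Phi(o)=\ell(z)$. The part after $z$ is treated in the same way with $I=[\ell(z)-R,\ell(z)]$. This proves the claim.

For fixed $t$, the vertex $z$ therefore determines $\gamma$. So at most $n^D$ paths $\gamma$ have a marking with $f_{\Gamma,W}(t)>0$. By (3), $\sum_{\Gamma,t}f_{\Gamma,W}(t)\le n^D$. Since $\theta(p;u,L)\le\|p\|$, this gives (a).

For (b), the sequence $p=p_{\Gamma,W,\eta}$ is a constant multiple of $\phi(s)M_s$. Here $M_s$ counts the configurations of the single block of $W$ that have sum $s$ and satisfy the constraints. Changing a one to a zero preserves the constraints, so double counting gives $sM_s\le NM_{s-1}$. For $s>s_0$ it follows that
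$$p(s)\le e\,(N/s_0)\,p(s-1)\le e^{L_1}p(s-1).$$
Hence $\theta(p;1,L)\le p(s_0)$.

For fixed $t$ and $\gamma$, the sum of $\rho_\Gamma(t)$ over markings with $S_W=s_0$ is at most the probability that some block with sum $s_0$ is selected. That probability is at most $Ne^{-s_0}$. Sum over the at most $n^D$ relevant paths and average over $t$. ∎

### 3.4. The gain from two independent layers

**Lemma 7.** *Let $W$ have positive height, let $1\le u\le U$ and let $L\ge1$. Then*
$$\Theta_W(u,L)\le\Theta_{W_1}(u,L),\tag{5}$$
$$\Theta_W(u,L)\le\tfrac23\sum_{i=1,3}\Theta_{W_i}\big(u,L+\log\tfrac32\big)+\tfrac49e^{-L}\,\Theta_{W_2}\big(u,L-\log\tfrac43\big).\tag{6}$$

*Proof.* We prove both inequalities for fixed $\Gamma$ and $\eta$, and then sum. All configurations below extend $\eta$. Put $p=p_{\Gamma,W,\eta}$, $F(s)=\sum_{j\le s}p(j)$ and $B=e^L$. For $b>1$ let
$$\vartheta_i(b)=\sum_{\eta'}\theta(p_{\Gamma,W_i,\eta'};u,\log b),$$
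where $\eta'$ runs over the extensions of $\eta$ to all variables outside $W_i$.

Since $p(s-u)/p(s)$ is nondecreasing on the support of $p$, there is an integer $s_*$ with
$$\theta(p;u,L)=F(s_*)-BF(s_*-u).\tag{7}$$

For $v\in\{0,u\}$, obtain $f^v$ from $f_{\Gamma,W}$ by two changes. Increase the allowance of every $J$ covering $W_2$ by $v$, and impose the extra constraint $S_W\le s_*+v$. The mass of $f^0$ is $F(s_*)$. Let $Z$ be the mass of $f^u$.

**Step 1: comparison with the children.** Fix the variables outside $W_i$. Every constraint from a subpath covering $W_i$ is then an upper bound on $S_{W_i}$, and so is the extra constraint. All other constraints are the same for $W$ and $W_i$. Hence there are integers $c_i$, depending only on the variables outside $W_i$, such that
$$f^0=f_{\Gamma,W_i}1\{S_{W_i}\le c_i\}\quad(i=1,2,3),\qquad f^u=f_{\Gamma,W_2}1\{S_{W_2}\le c_2+u\}.\tag{8}$$
The last identity uses $u\le U$. The two identities for $W_2$ give
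$$Z-bF(s_*)\le\vartheta_2(b).\tag{9}$$

Let $\xi$ be a configuration of the variables of $W_2$. Let $P_v(\xi,x,y)$ be the $f^v$-mass of the configurations that agree with $\xi$ and have $S_{W_1}=x$ and $S_{W_3}=y$. Write
$$A=P_0(\xi,x,y),\qquad A_1=P_0(\xi,x+u,y),$$
$$A_3=P_0(\xi,x,y+u),\qquad A_{13}=P_u(\xi,x+u,y+u).$$
In the rest of the proof, sums run over all $\xi$ and $x,y\in\mathbb Z$ with $x+S_{W_2}(\xi)+y\le s_*-u$. Then
$$\sum A=F(s_*-u),\qquad\sum A_1=\sum A_3=F(s_*),\qquad\sum A_{13}=Z.\tag{10}$$

Multiplying a sequence by $1\{s\le c\}$ does not increase $\theta$. Also, the positive part is subadditive. Thus (8) gives
$$\sum(A_i-bA)_+\le\vartheta_i(b),\qquad i=1,3.\tag{11}$$
With $b=B$, relations (7), (10) and (11) prove (5).

**Step 2: the layer inequality.** We claim that
$$A_1A_3\le A\,A_{13}.\tag{12}$$
Fix $\xi$. A subpath that involves variables of both $W_1$ and $W_3$ covers $W_2$. Therefore $f^v=g_1g_3\Psi_v$, where:

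- $g_1$ and $g_3$ are interval weights in the variables of $W_1$ and $W_3$ respectively, and do not depend on $v$;
- $\Psi_v$ is the indicator of the constraints covering $W_2$ and of the extra constraint.

Let $X_i$ be the sum of the last $i$ variables of $W_1$, and let $Y_j$ be the sum of the first $j$ variables of $W_3$, with $i,j\ge0$. Every constraint in $\Psi_v$ has the form $X_i+Y_j\le c+v$. As a function of integer vectors, $\Psi_v$ is therefore nonincreasing in $X$, and $\Psi_u(X+u\mathbf 1,Y)=\Psi_0(X,Y)$.

Let $q_1,q_3$ be the mass functions of the total sums under $g_1,g_3$. We may assume $A_1A_3>0$. Then $q_1(x)$, $q_1(x+u)$, $q_3(y)$ and $q_3(y+u)$ are positive. At these arguments,
$$P_v(\xi,x',y')=q_1(x')q_3(y')\pi_v(x',y'),$$
where $\pi_v(x',y')$ is the mean of $\Psi_v(X,Y)$ for independent $X,Y$ conditioned to have totals $x',y'$. Lemma 5, applied to $X$, gives
$$\pi_0(x+u,y)\le\pi_0(x,y),\qquad\pi_0(x,y+u)\le\pi_u(x+u,y+u).$$
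Multiplying these inequalities proves (12).

**Step 3: summation.** Put $b=\frac32B$ and $\tilde A_i=\min(A_i,bA)$. If $A>0$, then (12) and $(bA-\tilde A_1)(bA-\tilde A_3)\ge0$ give
$$A_{13}\ge\tilde A_1\tilde A_3/A\ge b(\tilde A_1+\tilde A_3)-b^2A.$$
The outer inequality is trivial if $A=0$. Sum it, using (10) and (11):
$$Z\ge3BF(s_*)-\tfrac94B^2F(s_*-u)-\tfrac32B\big[\vartheta_1(\tfrac32B)+\vartheta_3(\tfrac32B)\big].$$
By (9), $Z\le\frac34BF(s_*)+\vartheta_2(\frac34B)$. Hence
$$\tfrac94B\big[F(s_*)-BF(s_*-u)\big]\le\tfrac32B\big[\vartheta_1(\tfrac32B)+\vartheta_3(\tfrac32B)\big]+\vartheta_2(\tfrac34B).$$
Divide by $\frac94B$ and use (7) to obtain (6). ∎

### 3.5. Induction on the scale

Set
$$\lambda=20D,\qquad k=\frac{2\lambda(\lambda-1)}{\log2},\qquad\kappa=2e^{-0.3\lambda},$$
$$\psi(L)=2\lambda\min(L,2\lambda)+\tfrac34\lambda(L-2\lambda)_+.$$
Let $L_*=\max(4\lambda,L_1)$ and $K=n^De^{\psi(L_*+1)}$. Put $\bar L(1)=L_*$, and $\bar L(u)=4\lambda$ for $u\ge2$.

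**Lemma 8.** *If $W$ has height $h$, $u\in\{1,2,4,\dots\}$ and $\lambda-1\le L\le\bar L(u)+1$, then*
$$\Theta_W(u,L)\le K\kappa^hu^ke^{-\psi(L)}.$$

*Proof.* Throughout this range, $Ke^{-\psi(L)}\ge n^D$. So height $0$ follows from Lemma 6(a). Let $h\ge1$ and assume the bound at height $h-1$.

*Case 1: $u>U$.* Here $\kappa^hu^k\ge(\kappa2^k)^H\ge1$, so Lemma 6(a) suffices.

*Case 2: $u\le U$ and $\lambda\le L\le\bar L(u)$.* Use (6) and the induction hypothesis. The slopes of $\psi$ lie between $\frac34\lambda$ and $2\lambda$, so it suffices that
$$\tfrac43e^{-\frac34\lambda\log(3/2)}+\tfrac49e^{-\lambda+2\lambda\log(4/3)}\le\kappa.$$
This holds because $\frac34\log\frac32>0.3$ and $1-2\log\frac43>0.3$.

*Case 3: $\lambda-1\le L<\lambda$.* By Lemma 4(b), $\Theta_W(u,L)\le\Theta_W(2u,2L)$. The pair $(2u,2L)$ falls under Case 1 or 2. The bound follows since $\psi(2L)-\psi(L)=2\lambda L\ge k\log2$.

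*Case 4: $u\ge2$ and $4\lambda<L\le4\lambda+1$.* By Lemma 4(a), $\Theta_W(u,L)\le(1+e^{L/2})\Theta_W(u/2,L/2)$. The pair $(u/2,L/2)$ falls under Case 1 or 2. The bound follows since, for $\lambda\ge20$,
$$\log(1+e^{L/2})+\psi(L)-\psi(L/2)\le2\lambda+1+\tfrac34\lambda(2\lambda+\tfrac12)\le2\lambda(\lambda-1)=k\log2.$$

*Case 5: $u=1$ and $L>L_*$.* Iterating (5) and using Lemma 6(b) gives $\Theta_W(1,L)\le n^DNe^{-s_0}$. For large $n$ this is at most $n^D\kappa^H$, because $s_0\ge c\sqrt n$ and $H=O(\log n)$. ∎

### 3.6. Conclusion

Let $u$ be the largest power of two not exceeding $n^{1/(900D)}$. Since $k\le1170D^2$, we have $u^k\le n^{1.3D}$. Since $\log(1/\kappa)/\log3\ge4.8D$, relation (2) gives $\kappa^H\le Cn^{-2.4D}$. By Lemma 8,
$$\Theta_{W^*}(u,\lambda)\le Cn^{D-2.4D+1.3D}\le Cn^{-0.1}.$$

By (3) and (4), the functions $f_{\Gamma,W^*}$ have total mass at most $1$, and
$$\mathbb P(\mathcal G,\ a\le T\le a+w)\le\sum_{\Gamma,t}f_{\Gamma,W^*}(t)\,1\{a\le\omega(\gamma)\le a+w\}.$$
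For fixed $\Gamma$ and $\eta$, the weight $\omega(\gamma)$ is $S_{W^*}$ plus a constant. By Lemma 4(c), the right side is at most
$$(w+1)\sum_{\Gamma,\eta}\max p_{\Gamma,W^*,\eta}\le(w+1)\Big(4\Theta_{W^*}(u,\lambda)+\frac{2(\lambda+1)}u\Big).$$
This proves Theorem 3. ∎

## 4. Proof of Theorem 1

We use three known results. All hold for useful $\mu$ without moment assumptions.

- **(K)** [K1, Proposition 5.8]. For some $c,C>0$ and all $m$, the probability that some path from $0$ has at least $m$ edges and weight less than $cm$ is at most $Ce^{-cm}$.
- **(T)** [K1; CT, Theorem 4]. For a coordinate vector $\mathbf e$, the ratio $T(0,m\mathbf e)/m$ converges in probability to a finite constant. By the triangle inequality, the family $T(0,x)/|x|$ is tight.
- **(J)** [J, §1.3, with a one-edge pattern]. If $I$ is a Borel set with $\mu(I)>0$, there is $c>0$ with the following property. With probability tending to one as $|x|\to\infty$, every minimizing path from $0$ to $x$ has at least $c|x|$ edges with weight in $I$.

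We extract fair coins from the weights, a classical device in anti-concentration; compare [DHHX]. The coins have unequal effects on the weights, so we round a small fraction of them to have equal effects.

**Step 1: coins.** Choose $0\le b_1\le b_2<b_3\le b_4$ such that $[0,b_1]$, $[b_1,b_2]$ and $[b_3,b_4]$ have positive $\mu$-measure, and
$$(b_2-b_1)+(b_4-b_3)\le\Delta/8,\qquad\Delta:=b_3-b_2.$$
If the support has exactly two points, take $b_1=b_2$ and $b_3=b_4$ to be those points. Otherwise choose three support points and use small intervals around the larger two.

Let $\rho=\min(\mu[b_1,b_2],\mu[b_3,b_4])$. Independently, declare each edge *special* with probability $2\rho$. A special edge carries three independent variables: $\alpha_e\sim\mu(\cdot\mid[b_1,b_2])$, $\beta_e\sim\mu(\cdot\mid[b_3,b_4])$, and a fair coin $t_e$. Its weight is $\alpha_e+(\beta_e-\alpha_e)t_e$. Other edges receive the residual law, so that all weights have law $\mu$.

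**Step 2: rounding.** Put $\ell=|x|$ and $M=\lceil\sqrt\ell\rceil$. Split the special edges into $M$ equally likely classes by the quantile of $\beta_e-\alpha_e$, randomizing at atoms. In class $j$ this difference lies in $[g_{j-1},g_j]$, where $\Delta=g_0\le\dots\le g_M=9\Delta/8$. Put
$$\varepsilon_j=g_j-g_{j-1}+\frac\Delta{8M},\qquad h_j=g_{j-1}-\varepsilon_j.$$
Then $\sum_j\varepsilon_j=\Delta/4$ and $h_j\ge3\Delta/4$.

Define $\omega^j$ by changing the weight of each class-$j$ edge to $\alpha_e+h_jt_e$. When $t_e=1$, this lowers the weight by an amount in $[\varepsilon_j,2\varepsilon_j]$. The weights $\omega^j$ are i.i.d., and $\omega/2\le\omega^j\le\omega$.

Fix a large $C_0$. Constants below may depend on $d$, $\mu$ and $C_0$. By (K), there is $C_1\ge1$ such that, with probability tending to one, every path from $0$ of weight at most $C_0\ell$ stays in $[-C_1\ell,C_1\ell]^d$. In this box, let $\gamma,\gamma_j$ be the geodesics from $0$ to $x$ for $\omega,\omega^j$, and let $T,T_j$ be their respective weights.

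Let $N_j$ count the class-$j$ edges of $\gamma_j$. Let $V_j$ and $V_j'$ count the class-$j$ edges with $t_e=1$ on $\gamma$ and on $\gamma_j$. Testing each geodesic in the other environment gives
$$\varepsilon_jV_j\le T-T_j\le2\varepsilon_jV_j',\qquad\text{so}\qquad V_j\le2V_j'\le2N_j.\tag{13}$$

**Step 3: a second moment.** We claim that
$$\mathbb E[N_j^2;\ T_j\le C_0\ell]\le C\ell.\tag{14}$$
Fix $m\in\{1,2\}$ distinct edges. Consider the event that they lie on $\gamma_j$ and $T_j\le C_0\ell$. It is preserved when their $\omega^j$-weights are lowered. Let $\pi$ be its probability when those weights are set to $b_1$.

The event has probability at least $\mu([0,b_1])^m\pi$. Class-$j$ edges have $\omega^j$-weight at least $b_1$. So the probability that the event occurs and all $m$ edges have class $j$ is at most $M^{-m}\pi$. Summing over edges gives
$$\mathbb E[N_j^2;\,T_j\le C_0\ell]\le C\,\mathbb E\Big[\frac{|\gamma_j|^2}{M^2}+\frac{|\gamma_j|}M;\ T_j\le C_0\ell\Big],$$
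where $|\gamma_j|$ is the number of edges. On this event $\omega(\gamma_j)\le2C_0\ell$. Thus (K) gives $\mathbb E[|\gamma_j|^2;T_j\le C_0\ell]\le C\ell^2$, and (14) follows.

**Step 4: averaging over classes.** Given $\omega$, the edges with weight in $[b_3,b_4]$ are independently special with $t_e=1$, each with the same positive probability. By (J), for some $c\in(0,1)$,
$$\mathbb P\Big(T\le C_0\ell,\ \sum_jV_j<c\ell\Big)\to0.$$
Put $w=\ell^{1/(4000d)}$ and
$$\mathcal E=\Big\{a\le T\le a+w,\ T\le C_0\ell,\ \sum_jV_j\ge c\ell\Big\}.$$
Uniformly in $a$,
$$\mathbb P(a\le T(0,x)\le a+w)\le\mathbb P(\mathcal E)+\mathbb P(T(0,x)>C_0\ell)+o(1).\tag{15}$$

Let $\mathcal E_j=\mathcal E\cap\{V_j\ge c\ell/(2M)\}$. On $\mathcal E$ we have $\sum_jV_j1_{\mathcal E_j}\ge c\ell/2$. Take expectations and use Cauchy–Schwarz, (13) and (14):
$$\mathbb P(\mathcal E)\le\frac CM\sum_{j=1}^M\mathbb P(\mathcal E_j)^{1/2}.\tag{16}$$

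Fix $\Lambda\ge1$ and put $n=\lceil\Lambda\sqrt\ell\rceil$. All but at most $M/\Lambda$ classes satisfy $\varepsilon_j\le\Lambda\Delta/M$. Consider such a class. By (14), $\mathbb P(\mathcal E_j,N_j>n)\le C/\Lambda^2$. On $\mathcal E_j\cap\{N_j\le n\}$, relation (13) gives
$$a-4\Lambda^2\Delta\le T_j\le a+w,\qquad V_j'\ge\frac{c\ell}{4M}\ge\frac c{16\Lambda}\,n.$$

Condition on everything except the coins of the class-$j$ edges. Apply Theorem 3 to the weights $\omega^j/h_j$ in the box, with $\mathcal S$ the set of class-$j$ edges, $D=2.1d$ and $\delta=c/(16\Lambda)$. For large $\ell$ the box has at most $n^D$ vertices. Hence, uniformly in $a$ and in these $j$,
$$\mathbb P(\mathcal E_j,N_j\le n)\le C_\Lambda(w+1)\,\ell^{-1/(3780d)}\longrightarrow0.$$

Now (16) gives $\limsup_{|x|\to\infty}\sup_a\mathbb P(\mathcal E)\le C/\Lambda$, with $C$ independent of $\Lambda$. Let $\Lambda\to\infty$. Then let $C_0\to\infty$ in (15) and use (T). This proves the limit in Theorem 1. The variance bound follows by centering the interval at the mean. ∎

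## 5. Proof of Theorem 2

Put $\ell=|x|$. For last-passage percolation, negate the weights and replace each vertex by a directed edge carrying its weight. This gives a least-weight problem on an acyclic graph with at most $2(\ell+1)^d$ vertices. In either model, let $f$ be the density of the random edge weights.

Fix a small $\varepsilon>0$. By continuity of translation in $L^1$, there is $h>0$ such that $f_h(s)=\min(f(s),f(s+h))$ has integral at least $1-\varepsilon$. We have $\frac12f_h(s)+\frac12f_h(s-h)\le f(s)$. So each random weight can be generated as follows. With probability $\int f_h$, put the edge in $\mathcal S$ and give it weight $\alpha_e+ht_e$, where $\alpha_e$ has density proportional to $f_h$ and $t_e$ is an independent fair coin. Otherwise use the residual law and set $t_e=0$.

Given that the weight is $s$, the probability that $t_e=1$ is $\sigma(s)=f_h(s-h)/(2f(s))\le\frac12$. Its mean is at least $(1-\varepsilon)/2$. So a weight has $\sigma<\frac14$ with probability at most $2\varepsilon$.

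The probability that some path from the origin with $m$ random weights has $\sigma<\frac14$ at half or more of them is at most $(2d)^m2^m(2\varepsilon)^{m/2}$. For small $\varepsilon$ this is at most $2^{-m}$. Sum over $m\ge\ell$, and then apply a binomial tail bound given the weights. Outside an event of probability at most $Ce^{-c\ell}$, the geodesic has at least $\ell/16$ edges with $t_e=1$.

In the last-passage model, the geodesic has $\ell+1$ random weights. In the first-passage model, Chebyshev's inequality along a fixed path gives $T(0,x)\le C\ell$ with probability $1-O(1/\ell)$. By (K), with probability $1-O(1/\ell)$ the geodesic has at most $C'\ell$ edges, and so is also the geodesic in the box of radius $C'\ell$. We may take $C'\ge2$.

Condition on everything except the coins, and divide the weights by $h$. Theorem 3 with $n=\lceil C'\ell\rceil$ and $D=1.1d$ gives the bound $C\ell^{-1/(990d)}$, which implies the claim. ∎
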